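\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{certlemma}{Certificate Lemma}
\newtheorem*{phplemma}{Pigeonhole Lemma}
\newtheorem*{peellemma}{Peeling Lemma}
\newtheorem*{restrlemma}{Restriction Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\NP}{\mathsf{NP}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\Cert}{\mathrm{Cert}}
\newcommand{\AtMost}{\mathrm{AtMost}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\var}[1]{\mathsf{#1}}

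\title{Automating Tree-Like Cutting Planes is $\NP$-Hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that it is $\NP$-hard to distinguish unsatisfiable 3-CNF formulas of size $N$ that
\begin{enumerate}[label=(\arabic*),noitemsep]
\item have a \emph{tree-like} Cutting Planes (CP) refutation of length $N^{O(1)}$ with polynomially bounded coefficients, from those that
\item require length $2^{N^{\Omega(1)}}$ even in \emph{dag-like, semantic} CP with arbitrary coefficients.
\end{enumerate}
Hence tree-like CP is not automatable unless $\PP=\NP$, even by an algorithm that may output dag-like proofs. This strengthens both main theorems of G\"o\"os, Koroth, Mertz, and Pitassi (STOC 2020). They proved $\NP$-hardness with a dag-like refutation in (1), and their tree-like result needed a conjecture about hitting sets. Our reduction combines a list-recoverable code with two pigeonhole principles. The lower bound uses a random restriction that hides each relevant bit among irrelevant ones.
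\end{abstract}

\tableofcontents

\section{Introduction}

Knowing that a formula has a short refutation need not help us to find one. Bonet, Pitassi, and Raz~\cite{BPR00} gave a name to the proof systems for which it does.

\begin{quote}
\textbf{\textit{Automatability.}} A proof system is \emph{automatable} if some algorithm refutes every unsatisfiable CNF formula in that system, in time polynomial in the size of the formula and of its shortest refutation.
\end{quote}

\emph{Dag-like systems.} Atserias and M\"uller~\cite{AM20} proved that automating Resolution is $\NP$-hard. The same is now known for Cutting Planes (G\"o\"os, Koroth, Mertz, and Pitassi~\cite{GKMP20}), for several algebraic systems~\cite{RGNPRS21}, for $k$-DNF Resolution~\cite{Gar24}, and for an OBDD-based system~\cite{IR22}.

\emph{Tree-like systems.} Tree-like Resolution can be automated in quasipolynomial time~\cite{BP96}. Its hardness results~\cite{AR08,MPW19,Rez21} therefore start from stronger assumptions than $\PP\neq\NP$, such as the Exponential-Time Hypothesis (ETH). Hardness for tree-like Cutting Planes has been obtained by lifting these results with small gadgets~\cite{GKMP20,LMMPZ22,Mer22}. It inherits assumptions of the same kind, and the resulting time lower bounds are at most quasipolynomial. In particular, \cite{GKMP20} assumes that a gap version of Hitting Set has no nontrivial algorithm. ETH itself has recently been reported false; see~\cite{MIT26} for an account and for a weaker substitute.

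\paragraph{This work.}
We show that tree-like Cutting Planes needs no special assumption. Automating it is $\NP$-hard with an exponential gap, and a single reduction covers the tree-like and dag-like systems together.

\subsection{Cutting Planes}

The lines of a Cutting Planes (CP) proof~\cite{CCT87} are integer linear inequalities $\sum_v a_v v\geq b$ over boolean variables $v$. The axioms are $v\geq0$, $-v\geq-1$, and the clauses of the formula. A clause is read as ``the sum of its literals is at least $1$'', with $\neg v$ read as $1-v$. A \emph{refutation} ends in $0\geq1$, and its \emph{length} is its number of lines. It is \emph{tree-like} if no line is used more than once as a premise; axioms may be restated.

Our upper bound uses only the two original rules: take a nonnegative integer combination of two lines, or divide a line by the gcd of its coefficients and round the right-hand side up. Our lower bound allows the \emph{semantic} rule, which derives from two lines any inequality that they imply over the boolean cube.

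\subsection{Main result}

Throughout, $n$ is larger than a suitable constant, as can be arranged by adding dummy variables.

\begin{theorem}[Main]\label{thm:main}
Every 3-CNF formula $F$ on $n$ variables can be transformed in deterministic polynomial time into an unsatisfiable 3-CNF formula $\calA(F)$ with the following properties.
\begin{itemize}[label=$-$,noitemsep]
\item For satisfiable $F$, there is a \emph{tree-like} CP refutation of $\calA(F)$ whose length and coefficients are bounded by $n^{O(1)}$.
\item For unsatisfiable $F$, every \emph{dag-like semantic} CP refutation of $\calA(F)$ has length more than $2^n$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:main}
Suppose an algorithm outputs a semantic CP refutation of every unsatisfiable 3-CNF formula in time $\tau(N+L)$, where $N$ is the size of the formula, $L$ is the size of its shortest tree-like CP refutation, and $\tau$ is nondecreasing. If $\tau$ is polynomial, then $\PP=\NP$. If $\tau$ is quasipolynomial, or $\tau(x)=2^{x^{o(1)}}$, then $\NP$ can be decided in quasipolynomial time, or in time $2^{n^{o(1)}}$, respectively. Moreover, for some $\varepsilon>0$ it is $\NP$-hard to approximate tree-like CP length within a factor $2^{N^\varepsilon}$.
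\end{corollary}

\begin{proof}
Run the algorithm on $\calA(F)$ for $\tau(n^C)$ steps, where $C$ is a large constant. It halts if $F$ is satisfiable. Otherwise it cannot halt, because it has to print more than $2^n>\tau(n^C)$ lines. The last assertion follows from $N\leq n^{O(1)}$.
\end{proof}

Theorem~\ref{thm:main} implies the dag-like theorem of~\cite{GKMP20}, and it replaces the conjecture behind their tree-like non-automatability result by $\PP\neq\NP$. Their short dag-like refutations can be carried out in Resolution, which we do not claim for ours. We have not optimized $\varepsilon$, and we do not know whether it can be taken close to $1$.

\section{Overview of proofs}

\paragraph{Limitations of existing methods.}
The earlier tree-like reductions give their easy formulas short refutations in tree-like Resolution. By~\cite{BP96}, this cannot be done in Theorem~\ref{thm:main} unless $\NP$ has quasipolynomial-time algorithms. Our refutation must use a real advantage of CP, and it will use counting.

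\paragraph{Certified sets.}
We fix a polynomial-size universe of \emph{rows} and encode each assignment $a\in\{0,1\}^n$ as a set of $k$ rows, called a \emph{word}. The code is list-recoverable: a set $\Omega$ of at most $H$ rows, where $H\gg k$, contains only polynomially many words. Listing them gives a short certificate that $\Omega$ contains no word of a \emph{satisfying} assignment, whenever this is true. If $F$ is unsatisfiable, every set of at most $H$ rows has such a certificate. Now consider the statement
\begin{quote}
``There are $T=3nk+1$ certified sets, and each row is missing from at most $3n$ of them.''
\end{quote}
If $a$ satisfies $F$, each of the $T$ sets misses one of the $k$ rows in the word of $a$. This contradicts the pigeonhole principle, which is easy for tree-like CP. If $F$ is unsatisfiable, an adversary can answer consistently about any $3n$ sets and any $H$ rows at a time.

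\paragraph{Erasures.}
The statement can still be refuted by counting over \emph{all} rows, because the certified sets are small. To block this, we let the formula declare fewer than $M$ rows \emph{erased}; their variables are then unconstrained. We also give every assignment $M$ disjoint words. A prover who knows $a$ finds an unerased word by a second pigeonhole argument.

In the lower bound we erase random rows. Each relevant bit has many copies, of which we use a random one, and we group it with bits from erased rows. A linear inequality can constrain only a few bits of a group, and these rarely include the relevant one. Certificates are hidden in a similar way, among unused copies. In effect, every line of a short refutation then speaks about at most $n$ sets and $H/3$ rows, and the adversary wins.

\paragraph{The two bounds.}
Section~\ref{sec:defs} constructs $\calA(F)$ and checks that it is unsatisfiable. Theorem~\ref{thm:main} then follows from the next two statements, proved in Sections~\ref{sec:upper} and~\ref{sec:lower}.

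\begin{theorem}[Upper bound]\label{thm:upper}
If $F$ is satisfiable, then $\calA(F)$ has a tree-like CP refutation with length and coefficients at most $n^{O(1)}$.
\end{theorem}

\begin{theorem}[Lower bound]\label{thm:lower}
If $F$ is unsatisfiable, then $\calA(F)$ has no semantic CP refutation of length at most $2^n$.
\end{theorem}

\paragraph{Relation to earlier techniques.}
Using a satisfying assignment to prove a certificate sound goes back to Pudl\'ak~\cite{Pud03} and drives~\cite{AM20}. Selecting one copy of a block by a pointer, and viewing an inequality as a monotone function of many parties, both come from~\cite{GKMP20}. Discarding a few inputs for each line in turn follows~\cite{GGKS20,GKMP20} and is related to bottleneck counting~\cite{HC99}. Erasures resemble relativization~\cite{DR03}. Expanders and codes have been used to bound a list of candidate assignments by Umans~\cite{Uma99} and in OpenAI's reduction to the closest vector problem~\cite{OAI26}, which suggested our encoding. A gap between tree-like and dag-like computation also appears in~\cite{CRGS26}, for monotone formulas and circuits, by a subexponential-time reduction. What is new here is the covering statement above, and the use of erased rows to hide bits from CP without preventing it from counting.

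\section{Definitions}\label{sec:defs}

Let $q$ be the least power of two with $q\geq(32n)^8$. The set of \emph{rows} is $\calR=[n]\times\F_q\times\F_q^8$. We put
\[
D=|\calR|=nq^9,\quad M=q^8,\quad H=q^7,\quad k=nq,\quad T=3nk+1\leq4n^2q,\quad B=6nTD^2 .
\]
Resolution derivations may use weakening. We use the standard fact that tree-like CP simulates tree-like Resolution with polynomial overhead and polynomially bounded coefficients.

\subsection{Words}

We need the expanders of Guruswami, Umans, and Vadhan.

\begin{fact}[{\cite[Theorem 3.3]{GUV09}}]\label{fact:guv}
Let $f_0\in\F_q[X]$ be irreducible of degree $n$, and let $h,\mu\geq1$ be integers. Join each $f\in\F_q[X]$ of degree less than $n$ to the $q$ tuples
\[
\big(\xi,\ f(\xi),\ (f^h\bmod f_0)(\xi),\ \dots,\ (f^{h^{\mu-1}}\bmod f_0)(\xi)\big),\qquad \xi\in\F_q .
\]
Then any $K\leq h^\mu$ polynomials have at least $(q-(n-1)(h-1)\mu)K$ neighbors in total.
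\end{fact}

A suitable $f_0$ can be found in deterministic polynomial time~\cite{Sho90}. Take $\mu=8$ and $h=\lfloor q/(16n)\rfloor$. Then $h^8\geq q^8/(32n)^8\geq H$, and the expansion factor is at least $q/2$. View a bit string $\pi$ of length at most $n$ as the coefficient list of a polynomial, and write its neighbors as $(\xi,\Enc(\pi,\xi))$. For a \emph{shift} $j\in\F_q^8$, a string $\pi\in\{0,1\}^d$ with $d\in[n]$, and an assignment $a\in\{0,1\}^n$, define
\[
\Gamma_j(\pi)=\{(d,\xi,\Enc(\pi,\xi)+j):\xi\in\F_q\},\qquad
\Lambda_j(a)=\bigcup_{d\in[n]}\Gamma_j(a_1\cdots a_d).
\]
The sets $\Lambda_j(a)$ are the \emph{words} of $a$. We use two properties.
\begin{enumerate}[label=(W\arabic*),noitemsep]
\item For each $a$, the $M$ words $\Lambda_j(a)$ have size $k$ and partition $\calR$.
\item If $|\Omega|\leq H$, then for each $d$ and $j$, fewer than $H$ strings $\pi\in\{0,1\}^d$ have $\Gamma_j(\pi)\subseteq\Omega$.
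\end{enumerate}
The first is immediate. For the second, $H$ such strings would cover at least $Hq/2>H$ rows by Fact~\ref{fact:guv}.

\subsection{Certificates}

For variables $z=(z_c)_{c\in\calR}$, the formula $\AtMost_K(z)$ has auxiliary variables $u_{r,c}$ for $r\in[K]$ and the clauses
\[
\neg z_c\lor\bigvee_{r\in[K]}u_{r,c},\qquad\qquad \neg u_{r,c}\lor\neg u_{r,c'}\quad(c\neq c').
\]
An assignment to $z$ extends to a satisfying assignment exactly when it has at most $K$ ones. The following lemma is proved in Appendix~\ref{app:cert}.

\begin{certlemma}
From $F$ one can construct in polynomial time a CNF formula $\Cert_F$, over variables $(\omega_c)_{c\in\calR}$ and auxiliary variables, such that the following hold for $\Omega=\{c:\omega_c=1\}$.
\begin{enumerate}[label=(\alph*),noitemsep]
\item Every satisfying assignment of $\Cert_F$ has $|\Omega|\leq H$.
\item If $F$ is unsatisfiable, every $\Omega$ with $|\Omega|\leq H$ arises from a satisfying assignment of $\Cert_F$.
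\item If $a$ satisfies $F$, then for every $j$ the clause $\bigvee_{c\in\Lambda_j(a)}\neg\omega_c$ has a tree-like Resolution derivation from $\Cert_F$ of length $n^{O(1)}$.
\end{enumerate}
\end{certlemma}

\subsection{The formula}

We first define a formula $\calA_0(F)$ with wide clauses. It has \emph{erasure variables} $s_c$ and \emph{excuse variables} $e_{c,i,t,\beta}$, for a row $c\in\calR$, a \emph{slot} $i\in[3n]$, a \emph{block} $t\in[T]$, and a \emph{column} $\beta\in[B]$. Setting $e_{c,i,t,\beta}=1$ lets row $c$ spend its $i$-th slot on being absent from the $t$-th certified set.

The \emph{block formula} $\Phi_t$ consists of $\Cert_F$, whose variables we call \emph{private}, and the \emph{cover clauses}
\[
s_c\ \lor\ \omega_c\ \lor\ \bigvee_{i,\beta}e_{c,i,t,\beta}\qquad(c\in\calR).
\]
We repeat the literal of each unit clause, so that all widths are at least two. Let $W$ be the sum of the widths of the clauses of $\Phi_t$ plus twice the number of private variables. It does not depend on $t$. Put $m=8nWT$. For $p\in[m]$, let $\Phi_{t,p}$ be a copy of $\Phi_t$ with fresh private variables; the $s$- and $e$-variables are shared. With new \emph{pointer variables} $x_{t,p}$, the formula $\calA_0(F)$ consists of:
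\begin{itemize}[label=$-$,noitemsep]
\item \emph{Erasure clauses:} $\AtMost_{M-1}(s)$.
\item \emph{Row clauses:} $s_c\lor\neg e_{c,i,t,\beta}\lor\neg e_{c,i,t',\beta'}$ for all $c$, $i$, and $(t,\beta)\neq(t',\beta')$.
\item \emph{Pointer clauses:} $\bigvee_{p\in[m]}x_{t,p}$ for all $t$.
\item \emph{Guarded clauses:} $\neg x_{t,p}\lor C$ for all $t$, $p$, and clauses $C$ of $\Phi_{t,p}$.
\end{itemize}

\begin{lemma}
$\calA_0(F)$ is unsatisfiable for every $F$.
\end{lemma}

\begin{proof}
Given a satisfying assignment, choose for each $t$ a copy with $x_{t,p}=1$, and let $\Omega_t$ be its certified set. An unerased row $c$ has at most $3n<T$ true excuse variables. Some block $t$ therefore gets none of them, and its cover clause gives $c\in\Omega_t$. Hence $D<M+TH\leq(1+4n^2)q^8$, which contradicts $D=nq^9$.
\end{proof}

\subsection{3-CNF encoding}

We obtain $\calA(F)$ from $\calA_0(F)$ in two steps. First, replace each guarded clause $\neg x_{t,p}\lor\alpha_1\lor\cdots\lor\alpha_w$ by a \emph{witness clause} $o_1\lor\cdots\lor o_w$ on fresh variables, together with the \emph{link clauses}
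\[
\neg x_{t,p}\lor\neg o_r\lor\alpha_r\qquad(r\in[w]).
\]
Second, split every clause of width more than three into a chain of 3-clauses in the usual way, using fresh \emph{splitting variables}. This step affects only erasure, pointer, and witness clauses.

The construction takes polynomial time. Every clause of $\calA_0(F)$ has a tree-like Resolution derivation from $\calA(F)$ of polynomial length. In particular, $\calA(F)$ is unsatisfiable.

\section{Upper bound}\label{sec:upper}

We prove Theorem~\ref{thm:upper}. It suffices to refute $\calA_0(F)$, rederiving its clauses whenever they are needed. We use the familiar CP proof of the pigeonhole principle~\cite{CCT87,IPU94} with a side clause. Appendix~\ref{app:php} checks that it is tree-like and has small coefficients.

\begin{phplemma}
Let a set $V$ of variables be partitioned in two ways: into $K$ \emph{holes}, and into $K+1$ \emph{pigeons}. Let $C$ be a possibly empty disjunction of variables outside $V$. Then $C$ has a tree-like CP derivation from the clauses
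\[
C\lor\bigvee_{v\in P}v\quad(P\text{ a pigeon}),\qquad\quad C\lor\neg v\lor\neg v'\quad(v\neq v'\text{ in the same hole}),
\]
using each of them at most once, with length and coefficients polynomial in $|V|+|C|$.
\end{phplemma}

Fix an assignment $a$ satisfying $F$, write $\Lambda_j=\Lambda_j(a)$, and define
\[
C_j=\bigvee_{c\in\Lambda_j}s_c,\qquad E_{j,t}=\bigvee_{c\in\Lambda_j}\ \bigvee_{i,\beta}e_{c,i,t,\beta}.
\]

\paragraph{Step 1: Each block needs an excuse.}
Fix $j$ and $t$. For each $p$, apply part (c) of the Certificate Lemma to the copy $\Phi_{t,p}$, carrying the guard along. This gives $\neg x_{t,p}\lor\bigvee_{c\in\Lambda_j}\neg\omega_c$. Resolving with the guarded cover clauses of the rows in $\Lambda_j$ gives $\neg x_{t,p}\lor C_j\lor E_{j,t}$. Resolving these $m$ clauses with the pointer clause gives $C_j\lor E_{j,t}$. All of this is tree-like Resolution of polynomial length.

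\paragraph{Step 2: Each word is hit by an erasure.}
Fix $j$. Apply the Pigeonhole Lemma with $C=C_j$ to the excuse variables of the rows in $\Lambda_j$. The holes are indexed by the $3nk=T-1$ pairs $(c,i)$, and the pigeons by the $T$ blocks. The pigeon clauses come from Step 1, and the hole clauses are weakenings of row clauses. We obtain $C_j$.

\paragraph{Step 3: There are too few erasures.}
Resolve $C_j$ with the clauses $\neg s_c\lor\bigvee_r u_{r,c}$ to get $\bigvee_{c\in\Lambda_j}\bigvee_r u_{r,c}$. By (W1), these are the clauses of $M$ pigeons on the variables $u_{r,c}$, and the indices $r$ form $M-1$ holes. The Pigeonhole Lemma with empty $C$ yields $0\geq1$.

\medskip
Each intermediate clause is used once, so the refutation is tree-like. Its length and coefficients are polynomial in $n$. \qed

\section{Lower bound}\label{sec:lower}

We prove Theorem~\ref{thm:lower}. Let $F$ be unsatisfiable, and suppose that $\ell_1,\dots,\ell_L$ is a semantic CP refutation of $\calA(F)$ with $L\leq2^n$.

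\subsection{Peeling a party}

\begin{definition}[Party]
A \emph{party} has a set $R$ of at least $2n$ \emph{cells} and an alphabet $\Sigma$ with $2\leq|\Sigma|<2^{n-1}$. The cells own disjoint sets of variables, and a symbol placed in a cell prescribes the values of the variables of that cell. An \emph{input} of the party is a string $y\in\Sigma^R$.
\end{definition}

Fix a party. Writing $\ell_g$ as $\sum_v a_vv\geq b$, let $\theta_g(y)$ be the contribution of the party's variables to the left-hand side on input $y$. Put $G_0=\Sigma^R$. For $g=1,\dots,L$, let the \emph{layer} $X_g$ consist of the $\lceil4^{-n}|\Sigma^R|\rceil$ elements of $G_{g-1}$ with the smallest values of $\theta_g$, breaking ties by a fixed order on $\Sigma^R$. Put $G_g=G_{g-1}\setminus X_g$. We say that $\ell_g$ \emph{pins} a cell if some symbol never occurs in that cell among the strings of $X_g$. These notions depend only on the party and the refutation.

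\begin{peellemma}
The layers are well defined, and:
\begin{enumerate}[label=(\alph*),noitemsep]
\item every symbol occurs in every cell among the strings of $G_L$;
\item $\theta_g(y')\leq\theta_g(y)$ for all $y'\in X_g$ and $y\in G_g$;
\item each line pins at most $2n|\Sigma|$ cells.
\end{enumerate}
\end{peellemma}

\begin{proof}
Since $|\Sigma^R|\geq4^n$, each layer has density between $4^{-n}$ and $2\cdot4^{-n}$. All layers together have density at most $2^{1-n}<1/|\Sigma|$. So the process never runs out of inputs, and (a) holds. Part (b) is the definition of $X_g$. If $f$ cells are pinned, then $4^{-n}\leq(1-1/|\Sigma|)^f\leq e^{-f/|\Sigma|}$, which gives (c).
\end{proof}

Put $\rho=q^4/2$. We use two kinds of parties.
\begin{itemize}[label=$-$]
\item \emph{Block parties.} These have cell set $[m]$. Block $t$ has one party for each private variable of $\Phi_t$. Its alphabet is $\{0,1\}$, and cell $p$ owns the copy of that variable in $\Phi_{t,p}$.

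Block $t$ also has one party for each clause $\alpha_1\lor\cdots\lor\alpha_w$ of $\Phi_t$. Its alphabet is $[w]$, and cell $p$ owns the variables $o_1,\dots,o_w$ of the $p$-th copy of the clause, with their splitting variables. Symbol $r$ sets $o_r=1$, sets the other $o$-variables to $0$, and sets the splitting variables so as to satisfy all pieces of the witness clause. We say that it \emph{designates} $\alpha_r$.

The alphabet sizes of the parties of one block add up to $W$.
\item \emph{Column parties.} For every $i,t,\beta$ and every set $R$ of $\rho+1$ rows, there is a party $(i,t,\beta,R)$. Its alphabet is $\{0,1\}$, and cell $c\in R$ owns $e_{c,i,t,\beta}$.
\end{itemize}

\subsection{Random restriction}

We now fix some variables and hand the rest to a collection of \emph{active} parties, each with one \emph{live} cell. All random choices are uniform and independent.
\begin{enumerate}[label=(\arabic*)]
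\item For each $t$ choose $p_t\in[m]$, and set $x_{t,p}=1$ iff $p=p_t$. All parties of block $t$ are active, with live cell $p_t$.
\item Choose $\rho$-element sets $U_1,\dots,U_\rho\subseteq\calR$, and let $S$ be their union. Set $s_c=1$ iff $c\in S$. Since $|S|\leq\rho^2<M$, we can fix the remaining variables of the split erasure and pointer clauses so that all these clauses are satisfied.
\item For each triple $(c,i,t)$ with $c\notin S$, choose $\beta=\beta(c,i,t)\in[B]$ and $\gamma\in[\rho]$. Activate the party $(i,t,\beta,U_\gamma\cup\{c\})$, with live cell $c$, and call it a party \emph{of row $c$}. Set to $0$ every excuse variable that no active party owns.
\end{enumerate}
A line \emph{holds} a block, or a row outside $S$, if it pins the live cell of one of the parties of that block or row.

\begin{restrlemma}
There is an outcome in which the active parties own disjoint sets of variables and every line holds at most $n$ blocks and at most $H/3$ rows.
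\end{restrlemma}

\begin{proof}
Two active parties can overlap only if $\beta(c,i,t)=\beta(c',i,t)$ for some $i$, $t$, and $c\neq c'$. This has probability at most $3nT\cdot D^2/(2B)=1/4$. Now fix a line $\ell_g$.

\emph{Blocks.} By the Peeling Lemma, at most $2nW$ indices $p$ are pinned in some party of block $t$. These indices do not depend on the restriction. So the blocks are held independently, each with probability at most $2nW/m=1/(4T)$. The probability that at least $n$ are held is at most $T^n(4T)^{-n}=4^{-n}$.

\emph{Rows.} We use the following Chernoff bound: if $Z$ is a sum of independent $[0,1]$-valued variables and $\tau\geq6\,\mathbf{E}Z$, then $\Pr[Z\geq\tau]\leq2^{-\tau}$. For a set $U$ of $\rho$ rows, define
\[
\varphi(U)=\Pr_{c,i,t,\beta}\big[\,c\notin U\text{ and $\ell_g$ pins cell $c$ of the party }(i,t,\beta,U\cup\{c\})\,\big],
\]
where $(c,i,t,\beta)$ is uniform in $\calR\times[3n]\times[T]\times[B]$. Let $U$ be uniform too. Conditioned on $c\notin U$ and on the set $R=U\cup\{c\}$, the row $c$ is uniform in $R$. The pinned cells are determined by $(i,t,\beta,R)$, and there are at most $4n$ of them. Hence $\mathbf{E}\,\varphi(U)\leq4n/\rho$. By the Chernoff bound,
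\[
\sum_{\gamma\in[\rho]}\varphi(U_\gamma)\leq24n
\]
except with probability $2^{-24n}$.

Fix $U_1,\dots,U_\rho$ for which this inequality holds. The number of triples $(c,i,t)$ whose party has its live cell pinned is now a sum of independent indicators. Its mean is at most
\[
3nTD\cdot\frac1\rho\sum_{\gamma}\varphi(U_\gamma)\ \leq\ \frac{72n^2TD}{\rho}\ \leq\ 576\,n^5q^6\ \leq\ \frac H{18}.
\]
So the probability that $\ell_g$ holds at least $H/3$ rows is at most $2^{-H/3}\leq2^{-24n}$.

A union bound over the lines gives total failure probability at most $1/4+2^n(4^{-n}+2\cdot2^{-24n})<1$.
\end{proof}

Fix such an outcome. Let $I_g$ and $J_g$ be the sets of blocks and rows held by $\ell_g$. A \emph{point} is a choice of input for every active party. Together with the restriction, it determines a total assignment to $\calA(F)$. Let $\calG_g$ be the set of points in which each party's input lies in its own set $G_g$. Thus $\calG_0\supseteq\calG_1\supseteq\cdots\supseteq\calG_L$.

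\subsection{Legal assignments}

For $c\notin S$, abbreviate the live variable $e_{c,i,t,\beta(c,i,t)}$ as $e(c,i,t)$. Every other excuse variable of row $c$ has been set to $0$, because the non-live cells of active column parties are rows of $S$.

\begin{definition}[Legality]
Let $I\subseteq[T]$ and $J\subseteq\calR\setminus S$. An assignment of symbols to the live cells of the blocks in $I$ and the rows in $J$ is \emph{legal} if there is an injection $\iota\colon I\to[3n]$ such that:
\begin{enumerate}[label=(L\arabic*)]
\item For each $t\in I$, the private variables of $\Phi_{t,p_t}$ satisfy $\Cert_F$; let $\Omega_t$ be the certified set. Each clause of $\Cert_F$ has a true literal designated. In the cover clause of row $c$, the designated literal is $s_c$ if $c\in S$, it is $\omega_c$ if $c\in\Omega_t\setminus S$, and it is $e(c,\iota(t),t)$ otherwise.
\item For each $c\in J$ and each slot $i$, at most one $t\in[T]$ has $e(c,i,t)=1$.
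\item For each $t\in I$ and $c\in J\setminus\Omega_t$, we have $e(c,\iota(t),t)=1$.
\end{enumerate}
A point is \emph{legal on $(I,J)$} if its symbols in these live cells form a legal assignment.
\end{definition}

The empty assignment is legal, and legality is preserved when $I$ or $J$ shrinks. The next claim is the only place where we use that $F$ is unsatisfiable.

\begin{claim}\label{clm:extend}
Let $I\subseteq I'$ and $J\subseteq J'$ with $|I'|\leq3n$ and $|J'|\leq H$. Every legal assignment on $(I,J)$ extends to a legal assignment on $(I',J')$.
\end{claim}

\begin{proof}
Extend $\iota$ to an injection on $I'$. For each new block $t$, use part (b) of the Certificate Lemma to certify $\Omega_t=J'$, and designate literals as in (L1). For each new row $c$, set $e(c,i,t)=1$ iff $t\in I'$ and $\iota(t)=i$. Then (L2) holds because $\iota$ is injective. Condition (L3) is vacuous for a new block, holds by construction for a new row, and is unchanged for an old block and an old row.
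\end{proof}

\begin{claim}\label{clm:axiom}
For every clause of $\calA(F)$ there are $I$ and $J$, each of size at most one, such that every point legal on $(I,J)$ satisfies the clause.
\end{claim}

\begin{proof}
All points satisfy the pieces of the erasure, pointer, and witness clauses. They also satisfy the row clauses with $c\in S$ and the link clauses with $p\neq p_t$. For a row clause with $c\notin S$, take $J=\{c\}$ and use (L2).

It remains to consider a link clause $\neg x_{t,p_t}\lor\neg o_r\lor\alpha_r$. Take $I=\{t\}$. Take $J=\{c\}$ if the link comes from the cover clause of a row $c\notin S$, and $J=\emptyset$ otherwise. If $o_r=1$, then $\alpha_r$ is the designated literal, which is true by (L1) and (L3).
\end{proof}

\subsection{Proof of the lower bound}

\begin{lemma}\label{lem:induction}
Every point of $\calG_g$ that is legal on $(I_g,J_g)$ satisfies $\ell_g$.
\end{lemma}

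\begin{proof}
We use induction on $g$. Suppose that $y\in\calG_g$ is legal on $(I_g,J_g)$ and falsifies $\ell_g$. Then $\ell_g$ is not a boolean axiom. Enlarge $(I_g,J_g)$ to a pair $(I',J')$ as follows. If $\ell_g$ is a clause, add the sets from Claim~\ref{clm:axiom}. If $\ell_g$ is derived, add the blocks and rows held by its two premises. In both cases $|I'|\leq3n$ and $|J'|\leq H$. By Claim~\ref{clm:extend}, the live symbols of $y$ on $(I_g,J_g)$ extend to a legal assignment on $(I',J')$.

Consider a party of a block in $I'\setminus I_g$ or of a row in $J'\setminus J_g$. Its live cell is not pinned by $\ell_g$. Its layer $X_g$ therefore contains an input that has the required symbol in the live cell. Switch every such party to such an input, keep all other inputs, and call the resulting point $y'$.

The point $y'$ lies in $\calG_{g-1}$ and is legal on $(I',J')$. By part (b) of the Peeling Lemma, no party's contribution to the left-hand side of $\ell_g$ has increased. Hence $y'$ still falsifies $\ell_g$.

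If $\ell_g$ is a clause, this contradicts Claim~\ref{clm:axiom}. Otherwise, by soundness of the semantic rule, $y'$ falsifies a premise $\ell_{g'}$ with $g'<g$. But $y'\in\calG_{g-1}\subseteq\calG_{g'}$, and $y'$ is legal on $(I_{g'},J_{g'})$. This contradicts the induction hypothesis.
\end{proof}

By Claim~\ref{clm:extend}, there is a legal assignment on $(I_L,J_L)$. Each party has a single live cell, so by part (a) of the Peeling Lemma some point of $\calG_L$ realizes this assignment. Lemma~\ref{lem:induction} says that this point satisfies $\ell_L$, which is $0\geq1$. This contradiction proves Theorem~\ref{thm:lower}. \qed

\appendix

\section{Proof of Certificate Lemma}\label{app:cert}

For each shift $j$, the certificate is the tree of those prefixes whose rows stay inside $\Omega$. We store this tree in a perfect hash table. A prover who knows $a$ and the hash seed then knows where to look for each prefix of $a$.

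\paragraph{Construction.}
Fix a prime $Q$ with $n^2H^2<Q\leq2n^2H^2$. For a \emph{seed} $\sigma\in\Z_Q$ and a string $\pi\in\{0,1\}^d$, let $f_\sigma(\pi)=\sum_{r=1}^d\pi_r\sigma^{r-1}\in\Z_Q$. Then $f_\sigma(\pi b)=f_\sigma(\pi)+b\sigma^d$. Two distinct strings of the same length $d\leq n$ collide for fewer than $n$ seeds.

An \emph{entry} is a tuple $\nu=(j,\sigma,d,z)$ with $j\in\F_q^8$, $\sigma,z\in\Z_Q$, and $0\leq d\leq n$. It has a variable $\var{used}_\nu$ and $d$ variables that spell a \emph{label} $\pi_\nu$. If $d<n$, then for each $b\in\{0,1\}$ and $c\in\calR$ it also has:
\begin{itemize}[label=$-$,noitemsep]
\item variables $\var{go}_{\nu,b}$ and $\var{stop}_{\nu,b,c}$;
\item the gate variables of a polynomial-size circuit with input $\pi_\nu$, whose output $\var{in}_{\nu,b,c}$ says whether $c\in\Gamma_j(\pi_\nu b)$.
\end{itemize}
If $d=n$, it has the gate variables of a circuit that computes $\var{sat}_\nu=F(\pi_\nu)$. The formula $\Cert_F$ consists of $\AtMost_H(\omega)$, the usual clauses defining each gate from its inputs, and the following constraints.
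\begin{enumerate}[label=(C\arabic*),noitemsep]
\item $\bigvee_\sigma\var{used}_{(j,\sigma,0,0)}$ for every $j$.
\item $\var{used}_\nu\to\var{go}_{\nu,b}\lor\bigvee_c\var{stop}_{\nu,b,c}$.
\item $\var{stop}_{\nu,b,c}\to\var{in}_{\nu,b,c}$ and $\var{stop}_{\nu,b,c}\to\neg\omega_c$.
\item $\var{go}_{\nu,b}\to\var{used}_{\nu'}$ and $\var{go}_{\nu,b}\to(\pi_{\nu'}=\pi_\nu b)$, where $\nu'=(j,\sigma,d+1,z+b\sigma^d)$. The equality is written bit by bit.
\item $\var{used}_\nu\to\neg\var{sat}_\nu$ when $d=n$.
\end{enumerate}
This takes polynomial time to write down, and part (a) is immediate.

\paragraph{Proof of (b).}
Let $|\Omega|\leq H$, so that $\AtMost_H(\omega)$ can be satisfied. Fix $j$. Let $\Pi$ be the set of strings of length at most $n$ all of whose nonempty prefixes $\pi'$ satisfy $\Gamma_j(\pi')\subseteq\Omega$. It contains the empty string, and by (W2) it contains fewer than $H$ strings of each length. Fewer than $n^2H^2<Q$ seeds cause a collision between two strings of $\Pi$ of equal length. Choose a seed $\sigma$ that causes none.

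For each $\pi\in\Pi$, mark the entry $\nu=(j,\sigma,|\pi|,f_\sigma(\pi))$ as used and give it the label $\pi$. If $|\pi|<n$, treat each bit $b$ as follows. When $\pi b\in\Pi$, set $\var{go}_{\nu,b}=1$. Otherwise there is a row $c\in\Gamma_j(\pi b)\setminus\Omega$, and we set $\var{stop}_{\nu,b,c}=1$. Do this for every $j$. Set all other non-gate variables of the entries to $0$, and evaluate the gates. Constraints (C1)--(C4) hold by construction, and (C5) holds because $F$ is unsatisfiable.

\paragraph{Proof of (c).}
Set $\omega_c=1$ for all $c\in\Lambda_j(a)$. By the correspondence between decision trees and tree-like Resolution, it suffices to give a polynomial-size decision tree that finds a falsified clause under this partial assignment.

Query the variables $\var{used}_{(j,\sigma,0,0)}$ one at a time until one of them is true. If none is, (C1) is falsified. Otherwise we have found a seed $\sigma$, and we claim that unit propagation now reaches a conflict. Put $\nu_d=(j,\sigma,d,f_\sigma(a_1\cdots a_d))$. We show by induction on $d$ that, unless a conflict has already occurred, propagation marks $\nu_d$ as used and gives it the label $a_1\cdots a_d$.

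The case $d=0$ is clear. Assume the statement for some $d<n$, and let $\nu=\nu_d$ and $b=a_{d+1}$. The label of $\nu$ determines all its gates. For $c\notin\Gamma_j(a_1\cdots a_{d+1})$ we get $\var{in}_{\nu,b,c}=0$. Every other row $c$ lies in $\Lambda_j(a)$, so $\omega_c=1$. In both cases (C3) forces $\var{stop}_{\nu,b,c}=0$. Then (C2) forces $\var{go}_{\nu,b}=1$, and (C4) gives the statement for $d+1$. At $d=n$ we get $\var{sat}_{\nu_n}=F(a)=1$, in conflict with (C5).

To turn the propagation into a decision tree, query the forced variables in order. An unexpected answer falsifies a clause immediately, so this subtree has size linear in the number of variables. There are $Q$ such subtrees, one for each seed. \qed

\section{Proof of Pigeonhole Lemma}\label{app:php}

Let $\hat C$ be the sum of the variables of $C$. Take a hole $\{v_1,\dots,v_w\}$ and put $Y_r=v_1+\cdots+v_r$. We derive
\[
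Y_r\ \leq\ 1+(r-1)\hat C
\]
for $r=1,\dots,w$ in turn. For $r=1$ this is a boolean axiom. To pass from $r$ to $r+1$, multiply the current line by $r-1$ and add the $r$ clauses $v_i+v_{r+1}\leq1+\hat C$ for $i\leq r$. This gives
\[
rY_{r+1}\ \leq\ 2r-1+(r^2-r+1)\hat C .
\]
Adding boolean axioms for the variables of $C$ gives $rY_{r+1}-r^2\hat C\leq2r-1$. Dividing by $r$ and rounding gives $Y_{r+1}\leq1+r\hat C$. Each step uses the previous line once and uses only new clauses.

Summing the final lines of the $K$ holes gives $\sum_{v\in V}v\leq K+(|V|-K)\hat C$. Summing the pigeon clauses gives $\sum_{v\in V}v+(K+1)\hat C\geq K+1$. Together these yield $(|V|+1)\hat C\geq1$. If $C$ is empty, this is $0\geq1$. Otherwise one more division gives $\hat C\geq1$. The derivation is tree-like, and its length and coefficients are polynomial in $|V|+|C|$. \qed

\end{document}
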